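\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\Rey}{\mathrm{Re}}
\newcommand{\be}{\mathbf e}
\newcommand{\bn}{\mathbf n}
\newcommand{\bb}{\mathbf b}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fm}{\mathfrak m}
\newcommand{\sS}{\mathsf S}
\newcommand{\sE}{\mathsf E}
\newcommand{\sD}{\mathsf D}
\newcommand{\sX}{\mathsf X}
\newcommand{\sr}{\mathsf r}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}

\title[Non-uniqueness in weak $L^3$]{Non-uniqueness of mild solutions to the Navier--Stokes equations in $L^\infty_tL^{3,\infty}_x$ with smooth initial data}
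\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a non-zero finite-energy mild solution of the unforced three-dimensional Navier--Stokes equations that starts from rest and stays bounded in the critical space $L^{3,\infty}$. Such a solution branches off every Kato solution. It obeys a scale-invariant pointwise bound and has boundedly many singular points at each time. It also belongs to $L^{3+}_{t,x}$ and $L^2_tH^{1/2+}_x$. The gain comes from thin curved jets, which give a shear flow much more momentum than is needed to create them.
\end{abstract}

\maketitle

\section{Introduction}

We study the unforced Navier--Stokes equations on $\R^3$,
\[ \partial_tu-\Delta u+\PP\Div(u\otimes u)=0,\qquad \Div u=0,\qquad u(0)=u_{\rm in}, \]
where $\PP$ is the Leray projection. A \emph{mild solution} satisfies
\[ u=e^{t\Delta}u_{\rm in}-\cT(u\otimes u),\qquad \cT F(t):=\int_0^te^{(t-\tau)\Delta}\PP\Div F(\tau)\,d\tau . \]
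All solutions below are functions, and $u\otimes u$ is the pointwise product. The spaces
\[ \dot H^{1/2}\hookrightarrow L^3\hookrightarrow L^{3,\infty}\hookrightarrow \dot B^{-1+3/q}_{q,\infty}\hookrightarrow BMO^{-1},\qquad 3<q<\infty, \]
are invariant under the scaling of the equations.

Kato \cite{Ka} solved the Cauchy problem in $L^3$. Furioli, Lemari\'e-Rieusset and Terraneo \cite{FLT} showed that his solution is the only mild solution in $C_tL^3$; see also \cite{LM}. In the slightly larger class $L^\infty_tL^{3,\infty}$, uniqueness holds among \emph{small} solutions, by Meyer \cite{Me} and Yamazaki \cite{Ya}.

Three kinds of negative results are known. First, convex integration gives non-unique solutions from smooth data in supercritical classes. Buckmaster and Vicol \cite{BV} reached $C_tH^\beta$ for a small $\beta>0$, and Cheskidov and Luo \cite{CL} reached $L^p_tL^\infty_x$ for $p<2$; see also \cite{BCV,NW,Zh}. Second, uniqueness fails in critical spaces once bounded energy is given up. Fujii \cite{Fu} and Cheskidov and Hou \cite{CH} obtained this from singular stationary solutions in Besov spaces. Cheskidov, Dai and Palasek \cite{CDP} obtained it from an instantaneous blow-up. Third, uniqueness fails for certain large singular data, by Coiculescu and Palasek \cite{CP} and, in the Leray--Hopf class, by Hou, Wang and Yang \cite{HWY}; see also \cite{HQSZ}.

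These results leave open whether a critical bound and bounded energy together force a solution with smooth data to be the classical one. We show that they do not, even when the critical bound is in $L^{3,\infty}$ and the datum is zero.

\subsection{Failure of unconditional uniqueness}

\begin{theorem}[Non-uniqueness in $L^\infty_tL^{3,\infty}_x$]\label{thm:main}
There is a non-zero mild solution
\[ u\in L^\infty((0,\infty);L^{3,\infty})\cap C([0,\infty);L^2),\qquad u(0)=0 . \]
More generally, let $v\in C([0,T];L^3)$ be a mild solution and let $0<t_0<T$. There are $t_1\in(t_0,T)$ and a mild solution $u\in L^\infty((0,t_1);L^{3,\infty})$ such that
\[ u=v\ \text{ on }[0,t_0],\qquad u(t_1)\ne v(t_1),\qquad u-v\in C([0,t_1];L^2). \]
\end{theorem}

Thus the smallness condition in \cite{Me,Ya} cannot be removed for any datum in $L^3$.

\subsection{Singular set and regularity}
Distances in space-time are parabolic, so $(t,x)$ has size $|t|^{1/2}+|x|$.

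\begin{theorem}[Structure of the solutions]\label{thm:reg}
There are absolute constants $\gamma\in(0,1)$ and $C$ such that $w=u-v$ has the following properties on $[t_0,t_1]$.
\begin{enumerate}
\item There is a compact set $\Sigma$ with $|w(t,x)|\le C/\dist((t,x),\Sigma)$. Each time slice of $\Sigma$ has at most $C$ points, and the parabolic box dimension of $\Sigma$ is at most $2-\gamma$.
\item $w\in L^p_tL^q_x$ whenever $p,q\ge1$ and $\frac\gamma p+\frac3q>1$. In particular, $w\in L^p_{t,x}$ for $1\le p<3+\gamma$.
\item $w\in L^\infty_t\dot B^{-1+3/q}_{q,\infty}$ for all $q>3/2$, and $w\in L^2_tH^\beta_x$ for all $\beta<\frac{1+\gamma}2$.
\end{enumerate}
\end{theorem}

To our knowledge, no earlier non-zero solution starting from rest lies in $L^3_{t,x}$ or in $L^2_tH^{1/2}_x$. The exponent $1/2$ is also the limit of the intermittent scheme of \cite{BMNV} for the Euler equations. Karch and Zheng \cite{KZ} constructed moving singularities of size $|x|^{-1}$, but theirs carry a point force. Here the equations hold across $\Sigma$.

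\begin{remark}
Our solutions are not Leray--Hopf solutions, and $\gamma$ is very small. By Galdi's theorem \cite{Ga}, a solution in $L^4_{t,x}$ that starts from rest vanishes. The threshold exponent for $L^p_{t,x}$ therefore lies in $(3,4]$. We do not determine it.
\end{remark}

\subsection{Strategy}
We construct one approximate solution in a unit space-time cell. Its net effect at the unit scale is a small anisotropic stress. We cancel its error with rescaled copies of itself, placed in smaller cells of sizes $\ell_1,\dots,\ell_N$, and repeat. Both theorems follow if
\begin{equation}\label{e:goal} \textstyle\sum_j\ell_j^2\ll1, \end{equation}
because the small cells can then be staggered in time.

The sum in \eqref{e:goal} scales like momentum. The approximate solution is a slender jet whose momentum $\int|u|$ is almost of order one. Creating it by ordinary oscillations needs at least as much momentum, so \eqref{e:goal} just fails. We use fast jets on thin curved sheets instead. A jet that passes through $M$ bends exerts its centrifugal force $M$ times. It thereby delivers $M$ times its own momentum to the surrounding fluid.

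Several ingredients have earlier sources. Oscillatory potentials come from De Lellis and Sz\'ekelyhidi \cite{DLS}, and the slender jet is a Mikado flow \cite{DS}. Using a decaying oscillation to drive larger scales is the idea of \cite{CP,CDP}, and short oscillatory pulses appear in control theory \cite{AS}. Our expansions are related to Cheverry's strong oscillations \cite{Che} and to the slowly varying flows of Chemin and Gallagher \cite{CG}. The linearized inviscid Prandtl equation, which we meet in Section \ref{sec:jets}, was solved explicitly by Hong and Hunter \cite{HH}. Scheffer \cite{Sc} used a tree of rescaled copies for the Navier--Stokes inequality.

\subsection{Notation}
A \emph{stress} is a symmetric matrix field, and $T^\circ$ is the trace-free part of $T$. We write $a\odot b=\frac12(a\otimes b+b\otimes a)$, $x=(x_h,x_3)$, $\langle x\rangle=1+|x|$, and
\[ Q=[0,4]\times B_4,\qquad K_\rho(x)=\rho^{-3}\langle x/\rho\rangle^{-4}. \]
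The main small parameter is $L$. The notation $X\lessapprox Y$ means $X\le C(\log\frac1L)^CY$. We often use that the kernel of $\cT$ is bounded by $C(|x|+\sqrt t)^{-4}$.

\subsection{Organization}
Section \ref{sec:it} states two propositions, and Section \ref{sec:thms} deduces the theorems from them. Sections \ref{sec:shear} and \ref{sec:jets} explain how to change a shear flow at low cost. The propositions are proved in Sections \ref{sec:block} and \ref{sec:tree}.

\section{Iterative procedure}\label{sec:it}

In the first proposition, $\Phi$ is the useful stress, $R$ is the error, and $e$ is a majorant for the error.

\begin{prop}[Building block]\label{prop:block}
There is $\delta>0$ such that the following holds for all small $L$, with $s=L^{2\delta}$. There are stresses $S,\Phi$ supported in $[0,1]\times B_1$, a stress $R$ supported in $Q$, and positive functions $\omega(t),\rho(t),e(t,x)$ for $0\le t\le4$. The field $V=\PP\Div S$ is continuous, vanishes at $t=0$, and satisfies
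\begin{equation}\label{e:V}
\partial_tV-\Delta V+\PP\Div(1_QV\otimes V)=\PP\Div(\Phi+R).
\end{equation}
Moreover:
\begin{enumerate}
\item[(i)] $|\Phi|+\|S(t)\|_{L^1}\lessapprox s$, and $\iint\Phi^\circ=s'(e_3\otimes e_3)^\circ$ with $s'\gtrsim s$.
\item[(ii)] $|\nabla V|\le\omega$, $|V|\le\rho\omega$ and $1\le\rho^{-2}\le\omega\le L^{-5}$. On $Q$,
\[ |R|+s^{9/10}|V|\le e+s^{5/4}t^{-1/2}. \]
\item[(iii)] The functions $\omega,\rho,e$ change by a bounded factor when $t$ changes by at most $1/\omega$ and $x$ by at most $\rho$. Also $K_\rho*e\lesssim e\le s\omega$, and $e\le s^{3/2}t^{-1/2}$ if $|x|\ge1$ or $t\ge1$.
\item[(iv)] $\iint_Q\omega^{5/6}e^{2/3}\le s^{5/4}$.
\end{enumerate}
\end{prop}

\begin{prop}[Main iteration]\label{prop:tree}
Fix a sufficiently small $L$. Let $v$ be a mild solution on $[0,4]$ with $|v|\le s$. There is a mild solution
\[ u=v+Y+\sum_\fn U_\fn,\qquad u(0)=v(0),\qquad u(4)-v(4)=Y(4)\neq0, \]
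with $Y,U_\fn\in C_tL^2$ and $|Y|\lessapprox s\langle x\rangle^{-4}$. The index $\fn$ runs over an infinite rooted tree. Each node has a size $\ell_\fn$, an interval $I_\fn$ of length $4\ell_\fn^2$, and a path $X_\fn$. The following hold with $C=C(L)$.
\begin{enumerate}
\item[(i)] The root has size $1$. The children of $\fn$ have sizes $\ell_1\ell_\fn,\dots,\ell_N\ell_\fn$, for a fixed list with $\sum\ell_j^2\le1/100$.
\item[(ii)] The cells $Q_\fn=\{t\in I_\fn,\ |x-X_\fn(t)|\le4\ell_\fn\}$ are nested, and $|\dot X_\fn|\le C/\ell_\fn$.
\item[(iii)] $|U_\fn(t,x)|\le C1_{I_\fn}(t)\,\ell_\fn^3(\ell_\fn+|x-X_\fn(t)|)^{-4}$.
\item[(iv)] For all $t$ and $r$, at most $C$ nodes satisfy $t\in I_\fn$ and $r/2<\ell_\fn\le r$.
\end{enumerate}
\end{prop}

\section{Proofs of Main Theorems}\label{sec:thms}

By \cite{Ka,FLT}, the solution $v$ is bounded on $[t_0,T]$. After translating and rescaling, we may assume that $t_0=0$ and $|v|\le s$ on $[0,4]$. Apply Proposition \ref{prop:tree} and put $t_1=4$.

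Choose $\gamma\in(0,1)$ with $\sum\ell_j^{2-\gamma}<1$. For dyadic $r$, there are at most $Cr^{\gamma-2}$ nodes with $r/2<\ell_\fn\le r$. Let $w_r$ be the sum of their fields $U_\fn$. By (iii) and (iv),
\begin{equation}\label{e:wr}
\|w_r(t)\|_{L^q}\le Cr^{3/q-1},\qquad |\{t:w_r(t)\ne0\}|\le Cr^\gamma .
\end{equation}

\subsection{Proof of Theorem \ref{thm:main}}
By \eqref{e:wr}, $\sum w_r$ converges in $C_tL^2$. For every $r_0$, the sum over $r\ge r_0$ is bounded by $C/r_0$, and the sum over $r<r_0$ has $L^2$ norm at most $Cr_0^{1/2}$. Hence $|\{|\sum w_r|>2C/r_0\}|\lesssim r_0^3$, which is the $L^{3,\infty}$ bound. If $v=0$, then $u(4)=Y(4)$ lies in $L^2$ and is small in $L^3$. We continue it by Kato's global solution. \qed

\subsection{Proof of Theorem \ref{thm:reg}}
Let $\Sigma$ be the set of points that lie in a cell of every generation. It is compact. Each $Q_\fn$ meets $\Sigma$ and has parabolic diameter at most $C\ell_\fn$. The count of nodes gives the dimension bound, and (iv) bounds the number of points in a slice. If $(t,x)$ is at distance $d$ from $\Sigma$, then (iii) and (iv) give
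\[ \sum_\fn|U_\fn(t,x)|\le C\sum_r r^3(r+d)^{-4}\le C/d . \]
This proves (1). Summing \eqref{e:wr} proves (2).

For (3), write $w=-\cT F$ with $F=w\otimes w+2v\odot w$. On frequencies of size $2^j$, the operator $\cT$ gains $2^{-j}$. Since $F\in L^\infty_tL^{3/2,\infty}$, Bernstein's inequality gives the Besov bound. Let $3\le q\le4$ and $\frac\gamma4+\frac3q>1$. Then $F\in L^2_tL^{q/2}_x$ by (2), so the $j$-th block of $w$ has $L^2_{t,x}$ norm $O(2^{-j(5/2-6/q)})$. Let $3/q$ decrease to $1-\gamma/4$. \qed

\section{Changing a shear flow}\label{sec:shear}

In this section and the next, the viscosity is $\nu=1/\Rey$ with $\Rey$ large, and
\[ \lambda=\Rey^{0.48}. \]
Functions may depend on $\Rey$ and on a finite-dimensional parameter $p$. A function is \emph{tame} if it is bounded with all its derivatives in space and in $p$, uniformly in $\Rey$ and in time. Implicit constants may depend on these bounds. An exponent denoted by $C$ is always absolute.

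\subsection{Processes}
We use two geometries, with coordinates $(\xi,y)$ and a weight $m$.
\begin{itemize}
\item \emph{Plane:} $\xi=k_1\cdot x$, $y=k_2\cdot x$ and $m=1$. Here $k_1,k_2$ are tame functions of $p$, and $|k_1\times k_2|\gtrsim1$.
\item \emph{Cylindrical:} $\xi=x_3$, $y=|x_h|\in(1,4)$ and $m=y$.
\end{itemize}
Let $(\be,\bn,\bb)$ be the positive orthonormal frame with $\bn$ along $\nabla y$ and $\bb$ along $\nabla\xi\times\nabla y$. Components in this frame depend only on $(t,\xi,y,p)$, and $D$ denotes their derivatives in $(\xi,y,p)$. Velocities and stresses are invariant under $\bb\mapsto-\bb$. If a stress $\Pi$ is independent of $\xi$, then up to a gradient
\[ \Div\Pi=(\sD\Pi_{en})\be,\qquad \sD F:=m^{-1}|\nabla y|\,\partial_y(mF). \]

Put $\sS a=\nabla a+\nabla a^T$ and $\sE H=\Delta H-\sS\Div H$. For every stress $H$, the field $\Div\sE H$ is a gradient. Whenever $\Delta$ can be inverted, a stress $T$ satisfies
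\begin{equation}\label{e:id}
T=\sE\Delta^{-1}(T-\pi I)+\pi I-\sS\Delta^{-2}\curl\curl\Div T,\qquad \pi=\Delta^{-1}\Div\Div T .
\end{equation}

\begin{definition}\label{def:process}
A \emph{process of size $B$} on $[0,T]$, $T\lesssim1$, consists of a profile $U(t,y,p)$, a stress $\Pi(t,y,p)$, a vector potential $\chi$, a stress potential $H$, and step functions $\omega(t),\sr(t)$. The profile $U$ and $\Pi/B$ are tame, and $\partial_tU=-\sD\Pi_{en}$. The potential $\chi$ is continuous in time and vanishes at $t=0,T$. Put $a=\curl\chi$, $u=U\be+\Delta a$ and
\[ R=\big[(\partial_t-\nu\Delta)\sS a+u\otimes u-\nu\sS(U\be)-\Pi-\sE H\big]^\circ . \]
We require
\begin{gather*}
|D^{\le3}\chi|+|D^{\le2}\partial_t\chi|+|D^{\le2}H|\lesssim B,\qquad |D^4\chi|\lesssim B\omega,\\
|\nabla u|\le\omega,\qquad |R|\le\sr\le\nu\omega\lesssim B,\qquad\omega\ge\lambda .
\end{gather*}
There are boundedly many steps, each of length at least $1/\omega$. The \emph{cost} of a function $f(t)\ge0$ is
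\[ \cC[f]=\nu^{-1/6}\int_0^T\omega^{5/6}f^{2/3}\,dt . \]
\end{definition}

Thus $u$ solves the Navier--Stokes equations with force $\Div R$. The cost is subadditive, and $\cC[\sr]$ has the dimension of a velocity.

A \emph{problem} consists of $\alpha\in(0,1]$, functions $U^0,F$ with $U^0/\alpha$ and $F/\alpha$ tame, and a set $\cO$ of points $(y,p)$ containing the supports of $F$ and $\partial_yU^0$. A process \emph{solves} the problem if the following hold.
\begin{enumerate}
\item[(a)] $U(0)=U^0$, $U(T)=U^0+\sD F$, and $\int_0^T|D^k\Pi|\,dt\lesssim_kB\alpha$ for all $k$.
\item[(b)] Outside a prescribed small neighborhood of $\cO$, we have $\chi=H=R=0$ and $\Pi=u\otimes u$.
\item[(c)] Suppose a translation of $(y,p)$ preserves $\cO$ and carries the data and geometry at one value of $p$ to those at another. Then it does the same for $U$ and $\Pi$.
\end{enumerate}
By (c), periodic data give periodic $U$ and $\Pi$. Property (c) will be automatic. Our constructions are pointwise in $p$, and all cutoffs are mollified indicator functions of neighborhoods of $\cO$.

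\subsection{Laminates}
A \emph{laminate} is a triple $(U,\eta,\sX)$. Here $U(y)$ is tame, $\eta(y)$ is a tame function plus a constant multiple of $y$, and $\sX(y,\theta)$ is $1$-periodic with mean zero in $\theta$. It represents the potential
\[ \chi=\lambda^{-3}\sX(y,\lambda\phi)\,\bb,\qquad\phi=\xi-\eta(y). \]
Write $k=\nabla\phi=k_e\be+k_n\bn$. Then $k_e\gtrsim1$ is independent of $\eta$, and $k_n$ is a decreasing affine function of $\eta_y$. Put
\[ w=\Delta\curl\chi,\qquad\Psi=-m|k|^2\sX_{\theta\theta},\qquad\Omega=m^{-2}|k|^2\Psi_{\theta\theta},\qquad j=m^{-1}|\nabla\xi\times\nabla y| . \]
With a bar denoting the mean in $\theta$,
\begin{equation}\label{e:flux}
w=|k|^2\sX_{\theta\theta\theta}\,k\times\bb+O(\lambda^{-1}),\qquad
\overline{w_ew_n}=-m^{-2}k_ek_n\overline{\Psi_\theta^2}+O(\lambda^{-1}).
\end{equation}
We evolve laminates by the system
\begin{equation}\label{e:hyd}
\Omega_t+j(\Psi_\theta\Omega_y-\Psi_y\Omega_\theta)=\nu\lambda^2|k|^2\Omega_{\theta\theta},\qquad
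\eta_t=k_eU,\qquad U_t=-\sD\,\overline{w_ew_n}.
\end{equation}
The last equation uses the exact field $w$. In the next two lemmas, $B$ is at most a sufficiently small absolute power of $\Rey$.

\begin{lemma}[Evolution]\label{lem:evol}
Consider a time-dependent laminate whose derivatives up to a large absolute order are $O(B)$. Suppose it solves \eqref{e:hyd} up to $O(\lambda^{-5})$ in these norms, the last error being of the form $\sD\,O(\lambda^{-5})$. Let $\Pi$ be $U^2\be\otimes\be+\overline{w\otimes w}$, corrected by this error. Then there is $H$, supported where $\sX\not\equiv0$, for which the displayed bounds of Definition \ref{def:process} hold with size $B^C$ and
\[ \omega=B^C\lambda,\qquad\sr=B^C\lambda^{-2}. \]
\end{lemma}

\begin{proof}
The stress $T=(\partial_t-\nu\Delta)\sS a+2U\be\odot w+w\otimes w-\overline{w\otimes w}$ is a function of $(y,\lambda\phi)$ with mean zero in $\theta$. The field $\curl\Div T$ is the oscillating part of the residual in the vorticity equation.

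In both geometries, $m^{-1}\bb\cdot\curl u$ is transported without stretching. Its oscillating part is $\lambda\Omega+O(B^C)$. The transport operator is
\[ \partial_t+j(\Psi_\theta\partial_y-\Psi_y\partial_\theta)+O(B^C/\lambda)\,\partial_{y,\theta}, \]
because $\eta_t=k_eU$ removes the term of order $\lambda$. By \eqref{e:hyd}, $\curl\Div T=O(B^C)$.

On functions with mean zero in $\theta$, we have $\Delta=\lambda^2(|k|^2\partial_\theta^2+O(\lambda^{-1}))$. A finite Neumann series, local in $y$, inverts this operator up to any fixed power of $1/\lambda$. Use it in \eqref{e:id}. The last term there has order $-2$ in $\curl\Div T$, so it is $O(B^C\lambda^{-2})$. The first term defines $H$. Finally, $\nu\sS(U\be)=O(\lambda^{-2})$.
\end{proof}

To replace a profile $\sX^0$ by $\sX^1$, we freeze $y$ and treat it as a parameter. Each profile then defines a shear flow $|k|^2\sX_{\theta\theta\theta}\,k\times\bb$ in the plane geometry with covectors $(\nabla y,k)$. Measure velocity in a unit $A$ and $\theta$ in a unit $l$. The new Reynolds number is
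\[ \Rey'=Al\,\Rey^{0.52}. \]

\begin{lemma}[Insertion]\label{lem:ins}
Let $A^{\pm1},l^{\pm1}\le B$. Suppose that the frozen problem is solved by a process of size $B$, denoted by primes, with $U',\Pi'$ of period $1$ in $\theta$. Then $(U,\eta,\sX^0)$ can be joined to a laminate with profile $\sX^1$ in time $O(l/(A\lambda))$. The bounds of Definition \ref{def:process} hold with size $B^C$ and
\[ \omega=2A\lambda\omega'/l,\qquad|R|\le A^2|R'|+B^C/\lambda . \]
During this time $\eta_t=k_eU$, and $\int|D^k(\Pi-U^2\be\otimes\be)|\,dt\lesssim_kB^C\alpha'/\lambda$.

The same holds for a process that is trivial outside $|\theta|\le1/4$ and is repeated periodically. In that case the unit of $\theta$ may be $l$ times a tame function bounded below.
\end{lemma}

\begin{proof}
Write the primed process in the variables $(\lambda t,\lambda y,\theta)$, with the original unit of velocity. Its viscosity is $\lambda\nu$. The first four derivatives change by at most a factor $B^C$, and $\overline{\Pi'}/B^C$ is tame.

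Integrating $U'$ three times in $\theta$ gives a mean-zero potential $\chi_0$, equal to $\sX^0\bb$ and $\sX^1\bb$ at the two ends. The divergence of $\partial_t\sS\curl\chi_0+\Pi'-\overline{\Pi'}$ is a gradient. By \eqref{e:id}, this stress is $\sE H_0$ plus a multiple of $I$. With $\tilde\chi=\chi'+\chi_0$ and $\tilde H=H'+H_0$,
\begin{equation}\label{e:R'}
R'=\big[(\partial_t-\lambda\nu\Delta)\sS\curl\tilde\chi+u'\otimes u'-\overline{\Pi'}-\sE\tilde H\big]^\circ .
\end{equation}
Put $\Pi=U^2\be\otimes\be+\overline{\Pi'}$. Determine $U$ and $\eta$ from $U_t=-\sD\Pi_{en}$ and $\eta_t=k_eU$, and set
\[ \chi=\lambda^{-3}\tilde\chi(\lambda t,\lambda y,\lambda\phi;y,p),\qquad
H=\lambda^{-2}\tilde H(\lambda t,\lambda y,\lambda\phi;y,p)+2U\be\odot a . \]
For a constant vector $c$, we have $\sE(2c\odot a)=2c\odot\Delta a-(c\cdot\nabla)\sS a$. Hence
\[ R=\big[(\partial_t+U\be\cdot\nabla-\nu\Delta)\sS a+\Delta a\otimes\Delta a-\overline{\Pi'}-\sE(\lambda^{-2}\tilde H)\big]^\circ+O(B^C/\lambda). \]
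The operator $\partial_t+U\be\cdot\nabla$ annihilates $y$ and $\phi$. The covector $\nabla\phi$ moves by $O(B^C/\lambda)$ during the insertion. So the terms in which every derivative falls on a fast variable reproduce \eqref{e:R'} up to $O(B^C/\lambda)$. Every other term has an extra factor $1/\lambda$. It involves only $D^{\le3}\tilde\chi$, $D^{\le2}\partial_t\tilde\chi$, $D^{\le2}\tilde H$ and $\lambda\nu D^4\tilde\chi$, all of which are $O(B^C)$.

The chain rule gives the other bounds in the same way. The condition $\sr\le\nu\omega$ survives, because $\nu'\omega'\ge(\Rey')^{-0.52}\gg B^C/\lambda$.
\end{proof}

An evolution of bounded duration contributes at most
\begin{equation}\label{e:c1}
B^C\Rey^{0.57}\ \text{ to }\cC[1],\qquad B^C\Rey^{-0.07}\ \text{ to }\cC[\sr].
\end{equation}
An insertion contributes at most
\begin{equation}\label{e:c2}
B^C\cC'[1]\ \text{ to }\cC[1],\qquad 2A\,\cC'[\sr']+B^C\Rey^{-0.32}\,\cC'[1]\ \text{ to }\cC[\sr].
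\end{equation}

\subsection{Oscillatory pulses}

\begin{prop}\label{prop:plain}
Let $\varepsilon>0$. Every plane problem is solved by a process of size $\Rey^\varepsilon$ with $\cC[1]\lesssim\Rey^{0.57+\varepsilon}$ and $\cC[\sr]\lesssim\Rey^\varepsilon$.
\end{prop}

\begin{proof}
For $\kappa=1,\ 0.52,\ 0.52^2,\dots$, we prove that for every $\varepsilon$ there is a solution of size $\Rey^\varepsilon$ with
\[ \cC[1]\lesssim\Rey^{\max(\kappa,0.57)+\varepsilon},\qquad\cC[\sr]\lesssim\Rey^{\kappa+\varepsilon}. \]
For $\kappa=1$, use \emph{linear interpolation} on $[0,1]$. That is, take $\chi=H=0$ and $\Pi=U^2\be\otimes\be-2F\,\be\odot\bn$, with $\sr\sim1$ and $\omega\sim\Rey$.

Assume the claim for $\kappa$, and let $A$ be a small power of $\Rey$. We proceed in rounds. Before each round $\chi=0$, and the remaining flux $F$ is $\beta$ times a tame function. Initially $\beta=\alpha$.

Let $\zeta$ be a cutoff equal to $1$ on the support of $F$, and write
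\[ F=\beta\zeta^2(C_0+F/\beta)-\beta\zeta^2C_0 \]
with $C_0$ large. Each term is produced by one pulse. Take $\eta=\pm C_0y$, so that $k_n$ has the sign of that term and $|k_n|\gtrsim1$. Take $\sX=\beta^{1/2}A\,b(y,p)\sin2\pi\theta$. There is a tame $b$ for which $A^{-2}m^{-2}k_ek_n\overline{\Psi_\theta^2}$ equals the term. The pulse has three parts: insert $0\to\sX$, evolve for time $A^{-2}$, and insert from the final profile to $0$. Both insertions use the induction hypothesis, with velocity unit $A$, $l=1$ and $\alpha'=\beta^{1/2}$.

For the evolution, use the time $A^2t$ and the unknown $\sX/(\beta^{1/2}A)$. The nonlinear term in the first equation of \eqref{e:hyd} has mean zero in $\theta$, so we can solve that equation for $\sX_t$. The equations for the normalized profile and for $\eta$ then have right sides $O(A^{-1})$. The equation for $U$ has a right side $O(\beta)$ that depends only on these two unknowns. All right sides are local in $y$ and preserve tameness. Every two Picard iterations therefore gain $A^{-1}$, and finitely many iterations verify the hypothesis of Lemma \ref{lem:evol}.

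By \eqref{e:flux}, the flux remaining after the round is a tame function times
\[ \beta/A+B^C\beta^{1/2}/\lambda . \]
This is at most $2\beta/A$ as long as $\beta\ge(AB^C/\lambda)^2$. After boundedly many rounds, $\beta$ is below this threshold. We finish by linear interpolation with $\omega=\lambda$, which obeys \eqref{e:c1}.

Each round adds $O(\beta)$ to $\int|D^k(\Pi-U^2\be\otimes\be)|\,dt$, so (a) holds. Supports grow by an arbitrarily small fixed amount, so (b) holds. Finally, \eqref{e:c1} and \eqref{e:c2} give the claim for $0.52\kappa$, since $0.52\cdot0.57<0.32$ and the exponent of $B$ is at our disposal.
\end{proof}

\begin{remark}\label{rem:cyl}
The inductive step also works in the cylindrical geometry. It uses only plane problems of period $1$ whose sets have the form $\R\times\cO'$.
\end{remark}

\section{Thin curved jets}\label{sec:jets}

We now replace the loss $\Rey^\varepsilon$ by a gain. The large errors will lie on thin sheets, and we weight their cost by the volume fraction $\varphi$ of the sheets.

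\begin{prop}\label{prop:jets}
Let $\sigma=\Rey^{c}$, where $c>0$ is sufficiently small. Every plane problem of period $1$ with $\cO=\R\times\cO'$ is solved by a process of size $\sigma^C$ with $\cC[1]\lesssim\Rey^{0.58}$ and
\begin{equation}\label{e:sheets}
|R|\le\sr_0+\sr_11_{\{\dist(\lambda\phi,\mathbb Z)\le\varphi\}},\qquad
\cC[\sr_0]+\cC[\varphi^{3/2}\sr_1]\lesssim\sigma^{-1/200}.
\end{equation}
Here $\sr_0,\sr_1\le\sr$ and $\varphi\ge1/\sigma$ are step functions, and $\phi$ is the phase of a laminate. A step on which $\sr_1\ne0$ has length $O(1/(\sigma\lambda))$ and rate $\omega\ge\lambda\Rey^{0.2}$.
\end{prop}

\begin{proof}
Put $M=\sigma^{1/100}$, $A=\sigma/M$ and $T_0=M^2/\sigma$. The jets will have speed $A$ and fill a fraction $1/\sigma$ of space. In time $T_0$ they travel the distance $M$.

We again proceed in rounds, with $F/\beta$ tame. The flux matters only modulo functions of $p$. Let $\zeta(p)$ be a cutoff equal to $1$ near all $p$ at which $U$ or $F$ depends on $y$.

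\smallskip\noindent\emph{Step 1: The equation in a sheet.}
Let $\vartheta=\sigma\theta$. For $|\theta|\le1/2$, we look for
\[ j\Psi_\theta=\beta^{1/2}A\,\big(f(y,\vartheta)-J/\sigma\big),\qquad J=\int f\,d\vartheta, \]
with $f$ compactly supported in $\vartheta$. Let $\partial^{-1}$ denote the antiderivative with opposite limits at $\pm\infty$, and put $P=\partial_\vartheta^{-1}f$. Since $\Psi$ has mean zero,
\[ j\Psi=\beta^{1/2}A\,\sigma^{-1}\Big(P-\sigma^{-1}J\vartheta+\sigma^{-1}\int\vartheta f\,d\vartheta\Big). \]
Put $g=|k|^2$ and $v=j\Psi_\theta$. The first equation of \eqref{e:hyd} says that
\[ (gv)_t+gvv_y+\tfrac12g_yv^2-gj\Psi_yv_\theta-\nu\lambda^2g^2v_{\theta\theta} \]
is independent of $\theta$. We subtract its value outside the sheet.

Fix a tame periodic $\eta_0$, to be chosen in Step 3, and let $g_0$ be the corresponding $g$. Use the time $\tau=t/T_0\in[0,1]$, write $\eta=\eta_0+T_0\eta_1$, and put
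\[ \mathcal L=\int_0^1\sqrt{g_0}\,dy,\qquad z=\frac1{\mathcal L}\int_0^y\sqrt{g_0},\qquad n=\frac{\vartheta}{\sqrt{g_0}},\qquad q=\frac{\sqrt{g_0}}{\mathcal L}f . \]
The map $(y,\vartheta)\mapsto(z,n)$ has constant Jacobian $1/\mathcal L$. With $\mu=\beta^{1/2}M$, the system becomes
\begin{equation}\label{e:q}
q_\tau+\mu\big(qq_z-(\partial_n^{-1}q_z)\,q_n\big)=\frac{M^3}{\sigma}\mathcal N,\qquad
\partial_\tau\eta_1=k_eU,\qquad U_\tau=\beta\,\sD\mathcal F .
\end{equation}
Here $\mathcal N$ is a polynomial with tame coefficients in $q,\eta_1,U$, their derivatives, and their integrals in $n$. It collects the terms containing $g-g_0=O(T_0)$, the terms with a factor $1/\sigma$, and the viscous term, whose coefficient is $\nu\lambda^2\sigma^2T_0\le1/\sigma$. Each term contains at most two derivatives of $q$ and vanishes outside the support of $q$. By \eqref{e:flux},
\begin{equation}\label{e:F}
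\mathcal F=k_ej^{-2}\mathcal L^2\,\frac{k_n}{\sqrt{g_0}}\int q^2\,dn+O(1/\sigma).
\end{equation}
The remainder consists of integrals of the same polynomial type.

\smallskip\noindent\emph{Step 2: An approximate solution.}
Fix $q_0\in C_c^\infty(-1,1)$ with $\int q_0=0$. The function $\zeta q_0(n)$ annihilates the left side of the first equation in \eqref{e:q}. Put $\mathcal D=\partial_\tau+\mu q_0\partial_z$. Where $\zeta=1$, the linearized equation $\mathcal Dq-\mu q_0'\partial_n^{-1}q_z=G$ with zero initial data has the explicit solution
\begin{equation}\label{e:lin}
q=\mathcal D^{-1}G+\mu q_0'\,\partial_z\partial_n^{-1}\mathcal D^{-2}G,
\end{equation}
where $\mathcal D^{-1}$ is integration along characteristics. Where $\zeta\ne1$, all functions will be independent of $z$, by (c). So \eqref{e:lin} solves the linearized equation there too.

Call a function \emph{regular} if it is bounded with all derivatives in $(z,p,Mn,M\tau)$. The operator $\mathcal D^{-1}$ is independent of $p$ and preserves regularity. Hence \eqref{e:lin} loses only a factor $M$, and it preserves support in $|n|\le1$. The integral in $n$ of a regular function is tame.

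Now iterate \eqref{e:q} around $\zeta q_0$, using \eqref{e:lin}. The first correction to $q$ is $M^6/\sigma$ times a regular function. The quadratic term loses $M^2$. The unknowns $\eta_1$ and $U$ affect $q$ only through $\mathcal N$. Hence the differences of the iterates gain $M^{20}/\sigma$ every three iterations. The initial value of $q$ may also differ from $\zeta q_0$ by a regular function of size $\sigma^C/\lambda$; we subtract this difference and move it to the right side.

After finitely many iterations, Lemma \ref{lem:evol} applies with $B=\sigma^C$. Moreover, $U$ and $\Pi/\sigma^C$ are tame, and $\sigma^{3/4}(q-\zeta q_0)$ is regular.

\smallskip\noindent\emph{Step 3: The shape of the sheets.}
We choose $\eta_0$ so that
\[ \frac{k_n}{|k|}=c_0(p)+\frac{j^2F}{\beta k_e\mathcal L^2\|q_0\|_{L^2}^2}. \]
This expresses $\partial_y\eta_0$ in terms of the two numbers $c_0$ and $\mathcal L$. They must satisfy $\int_0^1\partial_y\eta_0=0$ and $\mathcal L=\int_0^1|k|$. Without the last term, these equations have the non-degenerate solution corresponding to $\eta_0=0$. If $\|q_0\|_{L^2}$ is a large constant, the implicit function theorem gives a tame solution. By \eqref{e:F}, the evolution produces the flux $F$ modulo functions of $p$, up to $\beta\sigma^{-1/2}$ times a tame function.

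\smallskip\noindent\emph{Step 4: Creating and removing the jets.}
Fix $q_1\in C_c^\infty(-1,1)$ with $\int q_1=1$. Put $\iota=\int q|_{\tau=1}\,dn$, so that $\sigma^{3/4}\iota$ is tame. We make one insertion before the evolution and four after it.
\[
\begin{array}{l|ccc}
\text{new value of }q&\text{velocity unit}&\text{unit of }\theta&\text{width in }\theta\\ \hline
\zeta q_0&A&\sigma^{-1}&\sigma^{-1}\\
\zeta q_0+\iota q_1&A&(M\sigma)^{-1}&\sigma^{-1}\\
\iota q_1&A&\sigma^{-1}&\sigma^{-1}\\
\iota\sigma^{-1/2}q_1(\sigma^{-1/2}n)&A\sigma^{-3/4}&\sigma^{-1}&\sigma^{-1/2}\\
0&A\sigma^{-5/4}&\sigma^{-1/2}&1
\end{array}
\]
The first four insertions preserve $\int q\,dn$. Their fluxes are therefore supported in a sheet of the stated width, outside which the shear profile is constant. We pose these four problems in the variable $n$, or $Mn$ in the second row, and use the last part of Lemma \ref{lem:ins}. The fifth problem is periodic in $\theta$.

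In each row, the profile and the flux are $\beta^{1/2}$ times tame functions in the stated units. We solve the problem by Proposition \ref{prop:plain}. By (b), its error $R'$ lies in the stated sheet. In each row, the velocity unit times the width is at most
\[ A/\sigma=1/M . \]

\smallskip\noindent\emph{Step 5: Conclusion.}
A round replaces $\beta$ by $\beta\sigma^{-1/2}+\sigma^C\beta^{1/2}/\lambda$. After boundedly many rounds, $\beta\le\sigma^C\lambda^{-2}$, and we finish by linear interpolation. Let $\sr_1$ account for the errors $R'$ of the first four rows, and let $\sr_0$ account for all other errors. By \eqref{e:c1} and \eqref{e:c2},
\[ \cC[\sr_0]+\cC[\varphi^{3/2}\sr_1]\lesssim\Rey^\varepsilon/M+\sigma^C\Rey^{-0.02}. \]
Choose $c$ small, and then $\varepsilon\le c/200$. The remaining assertions follow from Lemma \ref{lem:ins} and $\omega'\ge(\Rey')^{0.48}$.
\end{proof}

\section{Proof of Proposition \ref{prop:block}}\label{sec:block}

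Let $d(x)$ be the distance to the segment $\{x_h=0,\ |x_3|\le1/4\}$. Put
\[ r(t)=\min\big(1,\sqrt{L^2+t}\big),\qquad\Xi_r=K_r*1_{\{d\le r\}}\sim\langle d/r\rangle^{-3}\langle d\rangle^{-1}. \]
Then $\int_{B_4}\Xi_r^{2/3}\lessapprox r^2$, and $K_\rho*\Xi_r\lesssim\Xi_r$ for $\rho\le r$.

\subsection{Creation of a slender jet}
Take the cylindrical geometry with $\Rey=\sqrt s/L$ and one real parameter $p$. Let $U^0=0$, and fix a non-zero $F\in C_c^\infty((2,3)\times(-\frac18,\frac18))$. By Remark \ref{rem:cyl}, we can run the rounds of Proposition \ref{prop:plain} and use Proposition \ref{prop:jets} for the insertions.

Choose first $c$ and then the exponent of $A$ small. The resulting process has size at most $\Rey^{0.01}$, and $\cC[1]\lesssim\Rey^{0.58}$. The stress $\int_0^t\Pi$ is tame. Since $0.52\cdot0.58<0.32$, the cost weighted as in \eqref{e:sheets} is at most $\Rey^{-c_1}$, with an absolute $c_1>0$.

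Substitute $p=Lx_3$ in $\chi,H,U,\Pi$, and put
\[ S=\sS\curl\chi-\int_0^t\Pi,\qquad V=\PP\Div S=U\be+\Delta\curl\chi+V^{\rm out}. \]
The field $-\Div\int_0^t\Pi$ equals $U\be$ plus a gradient plus $L$ times a tame field supported in $|x_h|\le4$. Since $U$ is in the range of $\sD$, adding a field of the latter kind makes $U\be$ divergence-free. The kernel of $\PP$ then shows that $V^{\rm out}$ and its gradient are $\lessapprox L$, and decay like the inverse square of the distance to the cylinder.

Define $R=[(\partial_t-\nu\Delta)S+1_QV\otimes V-\sE H]^\circ$, with $Q$ expressed in the present units. A derivative falling on $p$ gives a factor $L$. So $R$ differs from the error of the process by $O(\Rey^{-0.97})$, with fourth-power decay. This adds only $\Rey^{0.58-0.64}$ to the cost.

Now multiply lengths by $L$ and velocities by $\sqrt s/L^2$. The viscosity becomes $1$, and \eqref{e:V} holds with $\Phi=0$ up to a time $t_*\lesssim L^3/\sqrt s$. Each integral $\int\omega^{5/6}\sr^{2/3}dt$ becomes $\sqrt s L^{-2}$ times the corresponding cost. During this period,
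\[ |V|\le A_0:=L^{-2.02},\qquad|V^{\rm out}|\lessapprox\sqrt s/L,\qquad\|S\|_{L^1}\le L^{1/2}. \]
The term $s^{9/10}|V-V^{\rm out}|$ is smaller than the error just added.

\subsection{Decay of the jet}
For $t\ge t_*$, define $V_0=0$ and
\[ S_{n+1}(t)=e^{(t-t_*)\Delta}S(t_*)-\int_{t_*}^te^{(t-\tau)\Delta}(V_n\otimes V_n)\,d\tau,\qquad V_{n+1}=\PP\Div S_{n+1}. \]
These fields are axisymmetric without swirl. For such a field $u$, regard $\varpi=(\curl u)\cdot\bb/|x_h|$ as a function on $\R^4\times\R$, radial in $\R^4$. With $\psi=(-\Delta_{\R^5})^{-1}\varpi$,
\[ u=(-x_h\partial_3\psi,\ 2\psi+x_h\cdot\nabla_h\psi), \]
and the iteration reads $(\partial_t-\Delta_{\R^5})\varpi_{n+1}=-V_n\cdot\nabla\varpi_n$.

Write $\varpi\in\mathcal X$ if $|\nabla_h^i\partial_3^k\varpi|\lessapprox r^{-4-i}\langle d/r\rangle^{-N}$ for all $i,k,N$. The Newtonian kernel then gives
\[ |\nabla_h^i\partial_3^k\psi|\lessapprox(r+d)^{-2-i}\langle d\rangle^{-1}. \]
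Consequently $|\nabla u|\lessapprox r^{-3}$, $\|u\|_{L^2}\lessapprox r^{-1}$ and $\|u_h\|_{L^2}\lessapprox1$. Recovering $u_3$ from $\curl u$ and $\partial_3u_h$ by radial integration also gives
\[ |u|\lessapprox r^{-2}\Xi_r+r^{-1}. \]

The bilinear term maps $\mathcal X\times\mathcal X$ into $r^{-2}\mathcal X$. The heat flow preserves the bounds defining $\mathcal X$, and $\int r^{-2}dt\lessapprox1$. Moreover, $\varpi_1\in\sqrt s\,(L/r)\mathcal X$, because $S(t_*)$ is $\sqrt s/L$ times a tame, compactly supported function of $(x_h/L,x_3)$. By induction,
\[ \varpi_{n+1}-\varpi_n\in s^{(n+1)/2}\mathcal X . \]
Fix $n$ with $s^{n/2}\le L^{10}$. We have
\[ \iint|V_n-V_1|^2\lessapprox s^2,\qquad\iint|(V_1)_h|^2\lessapprox sL^2,\qquad s\lesssim\iint|(V_1)_3|^2\lessapprox s . \]
The lower bound already holds on the set $d\le4L$, $t-t_*\le c_2L^2$, for a small constant $c_2$.

It follows that $\|S_n\|_{L^1}+\|S_{n+1}\|_{L^1}\lessapprox s$. By interior estimates for the heat equation, $S_n,S_{n+1},V_n,V_{n+1}$ and their derivatives are $\lessapprox s$ wherever $d\ge1/4$ or $t\ge1/4$.

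Let $\zeta$ be an axisymmetric cutoff supported in $[0,1)\times B_1$, equal to $1$ where $d\le1/4$ and $t\le1/4$. For $t\ge t_*$, set
\[ S=\zeta S_{n+1},\qquad\Phi=[\partial_t-\Delta,\zeta]S_{n+1},\qquad R=1_QV\otimes V-\zeta V_n\otimes V_n . \]
Then \eqref{e:V} holds, and $|\Phi|+\|V-V_n\|_{C^1}\lessapprox s$. Also
\[ \iint\Phi=\iint\zeta V_n\otimes V_n-\int S(t_*). \]
Together with axisymmetry, this proves (i). Finally, on $Q$,
\begin{equation}\label{e:late}
|R|+s^{9/10}|V|\le\Lambda_0s^{9/10}\big(s+\sqrt s\,L/r\big)r^{-2}\,\Xi_r+s^{5/4}t^{-1/2},\qquad\Lambda_0\lessapprox1 .
\end{equation}

\subsection{The majorant}
Partition $[0,4]$ into intervals $I_k$ with rates $\omega_k$. Before $t_*$, use the steps of the process, with their rates multiplied by $s^{-2}$. After $t_*$, use $\lessapprox1$ intervals of length about $r^2$ on which $r$ is essentially constant, with rates $Cr^{-3}$. In all cases $|I_k|\omega_k\gtrsim1$. Define
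\[ \omega(t)=\max_k\big(\omega_k^{-1}+\tfrac12\dist(t,I_k)\big)^{-1},\qquad\rho=\min(r,A_0/\omega). \]
These functions satisfy the conditions on $\omega$ and $\rho$ in (ii) and (iii).

On $I_k$, the quantity $|R|+s^{9/10}|V|$ is bounded by $s^{5/4}t^{-1/2}$ plus one or two terms of the form $\sr_k\Xi_r$ or $\sr_k1_{\Omega_k}$, with constants $\sr_k$. The sets $\Omega_k$ are the sheets in \eqref{e:sheets}.

The phase $\Theta$ of these sheets has $|\nabla\Theta|\sim\lambda_0\lambda_1/L$ and $|\nabla^2\Theta|\lesssim\lambda_0^2\lambda_1/L^2$. Here $\lambda_0$ and $\lambda_1$ are the values of $\lambda$ in the cylindrical and plane problems. During its step, a sheet moves by at most a multiple of its thickness. So we may take $\Omega_k$ independent of time and inside $\{d\le4L\}$, with volume $O(\varphi L^2)$ and thickness $b\sim\varphi L/(\lambda_0\lambda_1)$. The lower bound on the rate in Proposition \ref{prop:jets} gives $\rho\le\sigma^{-2}b$ on $I_k$.

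Let $\Omega_k^\rho$ be the $\rho$-neighborhood of $\Omega_k$. Since $K_\rho\lesssim(\rho/b)K_b$ for $|x|\ge b$,
\[ \int_{B_4}\big(K_\rho*1_{\Omega_k^\rho}\big)^{2/3}\lessapprox\big(\varphi+(\rho/b)^{2/3}\big)L^2\lesssim\varphi L^2 . \]

Let $e$ be a large constant times the sum of the corresponding terms
\[ \sr_k\gamma_k(t)\,\Xi_{r(t)},\qquad\sr_k\gamma_k(t)\,K_{\rho(t)}*1_{\Omega_k^{\rho(t)}}, \]
where $\gamma_k(t)=\exp(-C|\int_{I_k}^t\omega|)$ and the integral starts from the point of $I_k$ nearest to $t$. The logarithms of $\omega,\rho,r$ have derivatives $O(\omega)$. If $C$ is large, the factor $\gamma_k$ therefore absorbs their variation, and it suffices to estimate each term on $I_k$.

The bound $K_\rho*e\lesssim e$ follows from $K_\rho*K_\rho\lesssim K_\rho$. The bound $e\le s\omega$ follows from $\sr\le\nu\omega$ and \eqref{e:late}. For $|x|\ge1$, the early terms are $O(A_0L^2)$, which is much smaller than $s^{3/2}/r$. The late terms are $\lessapprox s^{9/10}(sr+\sqrt sL)$ when $|x|\ge1$ or $t\ge1$. This proves (ii) and (iii).

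For (iv), note that $\int_{I_k}\omega^{5/6}\lessapprox|I_k|\omega_k^{5/6}$, since $\dist(t,I_l)^{-5/6}$ is integrable. The early terms contribute $\lessapprox s^{-2}\Rey^{-c_1}$. The late terms contribute
\[ \lessapprox\max_{L\le r\le1}r^{1/6}s^{3/5}\big(s+\sqrt sL/r\big)^{2/3}\lesssim s^{19/15}+L^{1/6}. \]
Since $19/15>5/4$, property (iv) holds for small $\delta$ and $L$. \qed

\section{Proof of Proposition \ref{prop:tree}}\label{sec:tree}

We first describe one node in its own units. A child is obtained from its parent by Navier--Stokes scaling, a fixed rotation, and a time-dependent translation. A translation with velocity $c(t)$ adds only the term $\PP\Div(2c\odot W)$ to the equation for a divergence-free field $W$.

\subsection{Patches and children}
Divide $[0,1]$ into consecutive steps of length $h^2\sim s^{3/5}/\omega$. At the start of each step, tile space by cubes of side $h$. Keep the cubes that meet $B_2$, and transport them by the flow of $V$ during the step. This gives finitely many disjoint \emph{patches} $P_i$, which cover $[0,1]\times B_{3/2}$ and are barely distorted.

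Let $t_i$ be the middle of the step, $X_i(t)$ the trajectory of the center, and $c_i=\dot X_i$. Define $\ell_i$ and $d_i$ by
\[ \kappa s\ell_i^3=h_i^5e_i,\qquad e_i=C_1e(t_i,X_i(t_i)),\qquad d_i=\ell_i+|t-t_i|^{1/2}+|x-X_i(t)| . \]
Here $\kappa$ is a small absolute constant and $C_1$ is a large one. By Proposition \ref{prop:block},
\begin{equation}\label{e:sizes}
\ell_i\lesssim s^{1/5}h_i,\qquad\omega\ell_i^2\lesssim s,\qquad\sum_i\ell_i^2\lesssim s^{-7/6}\iint\omega^{5/6}e^{2/3}\le s^{1/12}.
\end{equation}

Each patch receives six children $\fm$ of size $\ell_i$. Their cells are disjoint, move with velocity $c_i$, and lie within $50\ell_i$ of $X_i$. A child starts at time $t_\fm=t_i+\tau_\fm\ell_i^2$, with a \emph{shift} $\tau_\fm\in[0,1]$. This gives (i) and (ii).

\subsection{Choice of the shifts}
Let $\ell_*=\min\ell_i$ and $r_n=\ell_*^{2n}$. Let $\mathcal G_n$ be the set of nodes of size at most $r_n$ whose parent has size greater than $r_n$. A node of $\mathcal G_n$ has at most $N_0$ descendants in $\mathcal G_{n+1}$, and the sum of their squared sizes is at most $1/100$ of its own. Nodes in no $\mathcal G_n$ get shift zero.

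The \emph{window} of a node is the union of its possible intervals. It has length $5\ell_\fn^2$ and is determined by the shifts of the ancestors. We claim that, for some $C_0$, the shifts can be chosen so that no time lies in more than $C_0$ windows of any one $\mathcal G_n$.

This holds for $n=1$ if $C_0\ge N_0$. Assume it for $n$. Cut time into intervals of length $5r_n^2$, and group the nodes of $\mathcal G_n$ by the interval in which their window starts. In one group, choose the shifts independently and uniformly. Extend each window of a descendant in $\mathcal G_{n+1}$ to the right by its own length. The extended window stays inside the window of its ancestor.

At a given time, the number of extended windows containing that time is a sum of at most $C_0$ independent variables. Each is bounded by $N_0$ and has mean at most $1/10$. By Hoeffding's inequality, the sum exceeds $C_0/2$ with probability at most $\exp(-cC_0/N_0^2)$. To control the original windows at all times, it suffices to test the extended ones on a grid. The number of grid points depends only on $\ell_*$.

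For large $C_0$, each group therefore has a choice with overlap at most $C_0/2$. Every time meets at most two groups, so the claim follows. It implies (iv).

\subsection{The fields}
Call a trace-free stress $E$ \emph{admissible} for a node if it vanishes off the patches and, on $P_i$,
\begin{equation}\label{e:adm}
|E|\le\kappa s\ell_i^3\big(h_i^{-1}d_i^{-4}+\ell_id_i^{-6}\big)+\kappa s\ell_i^{-1}\sum_{\fm}1_{Q_\fm}(t-t_\fm)^{-1/2}.
\end{equation}
The right side is $\gtrsim e_i$, and its integral over $P_i$ is $\lesssim\kappa s\ell_i^3$. Suppose that an admissible $E_\fn$ is given for every node.

The sum of the six matrices $(Oe_3\otimes Oe_3)^\circ$ vanishes when the vectors $Oe_3$ form two orthonormal frames. Its differential in the rotations is onto if the frames share no axis. By Proposition \ref{prop:block}(i), we can therefore rotate the six children, continuously in $E$, so that
\[ F_i:=-E1_{P_i}-\sum_\fm\Phi_\fm^\circ \]
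has integral zero. Here $\Phi_\fm$ is the rescaled copy of $\Phi$.

Put $\Lambda=s^{-1/10}$. Solve $(\partial_t+c_i\cdot\nabla-\Delta)S_i=F_i$ forward in time. Let $\zeta_i$ be a cutoff to $d_i\le\Lambda h_i$ that moves with $X_i$. Define
\[ z_i=\PP\Div(\zeta_iS_i),\qquad E_i'=[\partial_t+c_i\cdot\nabla-\Delta,\zeta_i]S_i . \]
These vanish outside a time interval of length $O(\Lambda^2h_i^2)\ll1/\omega$, which we call the \emph{life} of the patch. The kernel bounds and $\iint F_i=0$ give
\begin{equation}\label{e:z}
|z_i|\lessapprox s\ell_i^3d_i^{-4},\qquad\|\zeta_iS_i(t)\|_{L^1}\lessapprox s\ell_i^3,\qquad|E_i'|\lessapprox\Lambda^{-6}e_i1_{\{d_i\le\Lambda h_i\}}.
\end{equation}

The field of the node is $U_\fn=V+\sum z_i$, which satisfies (iii). Let $W_\fn$ be the sum of the fields of $\fn$ and all its descendants. By (iv), this sum converges in $C_tL^2$. In the units of $\fn$, it equals $\PP\Div$ of a stress supported in $[0,3]\times B_3$. By \eqref{e:sizes} and \eqref{e:z}, that stress has $L^1_x$ norm $\lessapprox s$. Hence
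\begin{equation}\label{e:tail}
|W_\fn|\lessapprox s\langle x\rangle^{-4}\quad\text{outside }Q .
\end{equation}
Let $Z_i=z_i+\sum_\fm W_\fm$, summed over the children in $P_i$. Let $\hat Z_i$ be the same sum with $W_\fm$ replaced by $1_{Q_\fm^c}W_\fm$, and put $\hat Z=\sum\hat Z_i$. By \eqref{e:z} and \eqref{e:tail}, $|\hat Z_i|\lessapprox s\ell_i^3d_i^{-4}$.

We also take a stress $E_*$ with $|E_*|\le\Lambda_1st^{-1/2}\langle x\rangle^{-4}$, where $\Lambda_1\lessapprox1$ will be fixed below. Put $Y=-\cT E_*$ and $u=v+Y+W_{\rm root}$. Then $|Y|\lessapprox s\langle x\rangle^{-4}$.

\subsection{Estimates on the new stress}
The \emph{background} $\beta$ of a node is $u-W_\fn$, written in the moving frame and the units of $\fn$. We claim that $|\beta|\le s^{9/10}$ on $Q$ for every node. This is clear for the root. Assume it for a given node.

Fix a point $(t,x)$. A patch $P_j$ that does not contain it has $d_j\gtrsim h$ there. Patches of $O(\Lambda^2)$ steps are alive at time $t$, and $|V-c_j|\lesssim\omega\min(d_j,\rho)$. Comparing sums with integrals and using Proposition \ref{prop:block}(iii), we obtain
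\begin{equation}\label{e:sums}
\sum_j|\hat Z_j|\lessapprox\Lambda^2he,\qquad\sum_j|V-c_j||\hat Z_j|\lessapprox\Lambda^2s^{3/5}e,\qquad\sum_j|E_j'|\lessapprox\Lambda^{-1}e .
\end{equation}
The first two sums omit the patch containing the point, and the third is over all patches.

On the cell of a child $\fm$ in $P_i$, the background of $\fm$ is $\ell_i(\beta+V-c_i+\hat Z)$. By \eqref{e:sizes} and \eqref{e:sums}, it is $\lessapprox s$. This proves the claim.

Outside $B_3$, each $Z_j$ is the gradient of a harmonic function. So the stress $2c_j\odot Z_j-(c_j\cdot Z_j)I$ is divergence-free there. Multiply it by a cutoff that vanishes on $B_{7/2}$ and equals $1$ outside $B_{15/4}$. The divergence of the product is smooth, compactly supported, and orthogonal to rigid motions. It is therefore the divergence of a stress supported in $B_4$. This yields a stress $T$, supported in $Q$ and linear in the $Z_j$, with
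\[ \PP\Div T=\PP\Div\Big(1_{Q^c}\sum_j2c_j\odot Z_j\Big),\qquad
|T|\lessapprox\Lambda^2s^{3/5}\rho\int_{B_3}e\lesssim s^{3/2}t^{-1/2}. \]
The last inequality uses $K_\rho*e\lesssim e$ at $|x|=3$.

Consider the stress
\[ N=1_Q\Big[R+2\beta\odot V+\sum_j\big(E_j'+2(\beta+V-c_j)\odot\hat Z_j\big)+\hat Z\otimes\hat Z\Big]-T . \]
By Proposition \ref{prop:block}(ii), we can split $R+2\beta\odot V$, with fixed weights, into a part bounded by $2e$ and a part bounded by $2s^{5/4}t^{-1/2}$. Let $G$ be the sum of the second part, of $-T$, and of all remaining terms of $N$ restricted to the complement of the patches. By \eqref{e:sums} and Proposition \ref{prop:block}(iii),
\begin{equation}\label{e:G}
|G|\le3s^{5/4}t^{-1/2}1_Q .
\end{equation}
This defines $G$ for every node. We set
\[ E^{\rm new}=\Big(N-G+\sum_\fm G_\fm\Big)^\circ, \]
where the sum is over the children, whose stresses are written in the units of the parent.

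The stress $E^{\rm new}$ is admissible. Indeed, on $P_i$ the term $2e$ is covered by taking $C_1$ large. The terms in \eqref{e:sums} and those involving $\beta\odot\hat Z_j$, $j\ne i$, are $o(e)$. The contributions of $\hat Z_i$ and the quadratic term satisfy
\[ |\beta+V-c_i||\hat Z_i|\lessapprox s^{3/5}\cdot s\ell_i^3h^{-1}d_i^{-4},\qquad|\hat Z|^2\lessapprox s^2\ell_i^6d_i^{-8}+\Lambda^4h^2e^2, \]
and $\Lambda^4h^2e\lesssim s$. Finally, by \eqref{e:G}, each $G_\fm$ is covered by the last term of \eqref{e:adm}.

At the root, with $\beta=v+Y$ and $W=W_{\rm root}$, put
\[ E_*^{\rm new}=\Phi+G+2v\odot Y+Y\otimes Y+1_{Q^c}(W\otimes W+2\beta\odot W). \]
We have $|\Phi|\lessapprox s$, while the other terms are $O(s^{5/4}t^{-1/2}\langle x\rangle^{-4})$. So the required bound on $E_*^{\rm new}$ holds for a suitable $\Lambda_1$.

\subsection{The fixed point}
The admissible families $(E_*,(E_\fn))$ form a convex set. It is compact and metrizable in the product of the weak $L^1$ topologies, since each component is dominated by a fixed integrable function.

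We have defined a map of this set to itself, and the map is continuous. Indeed, if a sequence of families converges, then the rotations converge. The fields $z_i$ and $Y$ are integrals against fixed kernels, so they converge pointwise. By (iii) and (iv), all $W_\fn$ converge in $L^2$. The new stresses then converge in $L^1$. The Schauder--Tychonoff theorem gives a fixed point.

At the fixed point, let
\[ \mathcal R_\fn=(\partial_t-\Delta)W+\PP\Div\big[1_Q(W\otimes W+2\beta\odot W)-\Phi-G\big], \]
with $W=W_\fn$, in the units of $\fn$. We have \eqref{e:V} and
\[ (\partial_t-\Delta)z_i=\PP\Div(F_i+E_i'-2c_i\odot z_i). \]
Add these identities and the definitions of $\mathcal R_\fm$ for the children. The stresses $\Phi_\fm$ cancel, and the remaining stress is $E^{\rm new}-E=0$ up to a multiple of $I$. Thus $\mathcal R_\fn=\sum_\fm\mathcal R_\fm$.

In the units of the root, a node of size $\ell$ contributes $O(\ell^3)$ when tested against a fixed smooth field. The sum of $\ell^3$ over a generation tends to zero. Hence $\mathcal R_{\rm root}=0$. Adding the equations for $v$ and $Y$ shows that $u\in v+C_tL^2$ solves the unforced equations in the sense of distributions, with $u(0)=v(0)$. It is therefore a mild solution.

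It remains to show that $Y(4)\neq0$. By Proposition \ref{prop:block}(i),
\[ \Sigma_*:=\iint E_*^\circ=s'(e_3\otimes e_3)^\circ+O(s^{5/4})\ne0 . \]
As $k\to0$, the Fourier transform of $Y(4)$ equals $-i\,\PP(k)\Sigma_*k+o(|k|)$. A non-zero trace-free symmetric matrix cannot have every vector as an eigenvector. So $Y(4)\ne0$. \qed

\end{document}
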